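# Convexity of Allen–Cahn–Nagumo and Fisher–KPP fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every time-monotone entire solution $u$ connecting $0$ to $1$ of the unbalanced equation $u_t=\Delta u+2u(1-u)(u-\theta)$ in $\mathbb R^N$, $N\le 10$, the function $u/(1-u)$ is convex in space and time. No symmetry or asymptotic shape is assumed. In particular, all level sets of all monotone travelling fronts are concave graphs. The result holds in any dimension for travelling fronts of moderate speed. It extends to the axially symmetric fronts of the balanced equation, and to all entire solutions of Fisher's equation in any dimension. We also construct a smooth bistable nonlinearity whose V-shaped front is not convex.

## 1. Introduction

### 1.1 Setting of the problem

We study the shape of the fronts of the Allen–Cahn–Nagumo equation
$$u_t=\Delta u+f(u),\qquad f(u)=2u(1-u)(u-\theta),\qquad (x,t)\in\mathbb R^N\times\mathbb R. \tag{1.1}$$
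Unless otherwise stated, $0<\theta<1/2$. The factor $2$ is a choice of units. With it, the planar fronts are the translates of $U(x\cdot\mathbf n+c_0t)$, $|\mathbf n|=1$, where
$$U(s)=\frac1{1+e^{-s}},\qquad c_0=1-2\theta .$$

By a *front* we mean an entire solution such that
$$0<u<1,\qquad u_t\ge0,\qquad u(x,-\infty)=0\ \text{ and }\ u(x,+\infty)=1\ \text{ for every }x .$$
The limits are only pointwise. A *travelling front* of speed $c>0$ is a front of the form $\Phi(x',x_N+ct)$, $x'\in\mathbb R^{N-1}$.

This class contains the V-shaped and conical fronts [HMR, NT], the pyramidal fronts [T1], the fronts attached to convex bodies [T2] and the shape-changing fronts of [GW]. By [GH, H] it contains every transition front in the sense of [BH]. We ask whether the region ahead of a front is always convex.

### 1.2 Connection with the forced mean curvature motion

Where a front is nearly flat, its level sets approximately follow the mean curvature motion with forcing $c_0$. Monneau, Roquejoffre and Roussier-Michon [MRR] studied the travelling graphs of this motion as a model for bistable fronts. They showed that the entire solutions of the associated eikonal equation are concave, and built a concave travelling graph asymptotic to each homogeneous one. Wang [W] proved that the blow-downs of bistable fronts of bounded width solve the eikonal equation. Such fronts are therefore convex at large scale.

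The geometric approximation says nothing near tips and edges, where the curvature radius is comparable to the width of the front. There is no general principle to replace it. The heat flow does not preserve convexity of level sets [IS], and semilinear problems in convex domains have non-convex solutions [HNS, Z].

The known positive results concern other situations. They include convex rings [Bo], large times in the Cauchy problem [LZ], and the mean curvature flow, with Hamilton's Harnack inequality [Ha] and the convexity of translating graphs in $\mathbb R^3$ [SX]. The differential Harnack inequalities of [CFT, CLPW, GWZ] for reaction-diffusion equations are scalar and do not control the Hessian. To our knowledge, exact convexity was unknown even for the V-shaped front of (1.1).

### 1.3 Main results

**Theorem 1.1 (Convexity of fronts).** *Let $u$ be a front of (1.1). Assume that*

*i. either $N\le10$,*

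*ii. or $N$ is arbitrary and $u$ is a travelling front of speed $c<3+5c_0$.*

*Then $u/(1-u)$ is a convex function of $(x,t)\in\mathbb R^{N+1}$.*

Write $c=c_0/\sin\alpha$, as in [MRR]. Case ii then covers all angles with $\sin\alpha\ge1/8$.

**Corollary 1.2 (Level sets).** *Under the same assumptions, let $\lambda\in(0,1)$. The set $\{u=\lambda\}$ is the graph $t=T_\lambda(x)$ of a smooth concave function, and $\{u(\cdot,t)<\lambda\}$ is convex for every $t$. For a travelling front, $\{\Phi=\lambda\}$ is the graph $x_N=\phi_\lambda(x')$ of a smooth concave function with $|D\phi_\lambda|\le\cot\alpha$.*

Concavity of the arrival time $T_\lambda$ is Hamilton's Harnack inequality for ancient flows, see [BL]. So that inequality holds, with no error term, for every level set of a front.

**Theorem 1.3 (Balanced equation).** *Let $\theta=1/2$ and $N\ge 2$, and assume $N\le10$ or $c\le3$. Then $u/(1-u)$ is convex for every travelling front of speed $c$ that is radial in $x'$. If $N=2$, this holds for every travelling front.*

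These are the fronts constructed in [CGHNR]. For Fisher's equation no restriction is needed.

**Theorem 1.4 (Fisher–KPP equation).** *Let $N\ge1$ and let $0<u<1$ be any entire solution of $u_t=\Delta u+u(1-u)$. Then $u/(1-u)$ is convex in $(x,t)$.*

The last result shows that Corollary 1.2 does not follow from bistability alone.

**Theorem 1.5 (A non-convex front).** *There is $f\in C^\infty([0,1])$ with simple zeros at $0,\frac12,1$, negative on $(0,\frac12)$, positive on $(\frac12,1)$, with $\int_0^1f>0$, for which a V-shaped travelling front $\Phi$ in $\mathbb R^2$ has a non-convex sublevel set $\{\Phi<\lambda\}$.*

We do not know whether Theorem 1.1 holds for all fronts when $N\ge11$. The restriction is used only in Lemma 2.5. We also leave open the balanced fronts without axial symmetry in dimension $N\geq3$.

The proof of Theorem 1.1 starts from the equation for $v=1/(1-u)$. It has the harmonic concavity required by the maximum principles of Korevaar and Kennington [Ko, Ke] (see also [ALL]) wherever $\Delta v\le4(1+c_0)v$. An estimate of Li–Yau type [LY] shows that fronts stay in this range.

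The main difficulty is that there is no boundary or initial time at which convexity is known. We penalise the convexity defect by $\eta$ times the distance between the points. This creates errors that are not $o(\eta^2)$. One of them is explicit, and a corrector turns it into a gain of order $c_0^3\eta^2$. The others are absorbed by a sub-solution built from the derivatives of $u$.

Section 2 contains the a priori estimates. Section 3 gives the inequality at a contact point, and Section 4 builds the sub-solution. Theorems 1.1 and 1.3 are proved in Section 5, Theorem 1.4 in Section 6 and Theorem 1.5 in Section 7. An interpolation lemma is proved in the appendix.

## 2. A priori estimates

The symbols $D$ and $\Delta$ act on $x$ only. We write $z=(x,t)$ and $e_t=(0,1)$. To a function $u$ with values in $(0,1)$ we attach
$$E=\frac u{1-u},\quad \psi=\ln E,\quad v=1+E,\quad \rho=u(1-u),\quad\beta=2u-1,$$
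$$P=1-|D\psi|^2,\qquad Z=\psi_t-c_0,\qquad X=|Z|+|P| .$$
The quantities attached to $\tilde u$ or $\underline u$ carry the same decoration. Thus $u=U(\psi)$, $d\beta/d\psi=2\rho$ and $d\rho/d\psi=-\beta\rho$. With $\kappa=1+c_0$,
$$\begin{aligned}\mathcal N[u]:=u_t-\Delta u-f(u)&=\rho\,(Z-\Delta\psi-\beta P)\\&=\frac1{v^2}\Big(v_t-\Delta v+\kappa+2-\kappa v+\frac{2(|Dv|^2-1)}v\Big).\end{aligned}\tag{2.1}$$

Now let $u$ solve (1.1) and set $\mathcal L=\partial_t-\Delta+2\beta D\psi\cdot D$. From $Z=\Delta\psi+\beta P$ we get
$$\mathcal L\psi=c_0+\beta(1+|D\psi|^2),\qquad\mathcal LZ=2\rho P\psi_t,\qquad\mathcal LP=2|D^2\psi|^2-4\rho P|D\psi|^2. \tag{2.2}$$

All derivatives of an entire solution $0<u<1$ are bounded. If $\psi(z_n)$ is bounded, a subsequence of $u(z_n+\cdot)$ converges in $C^\infty_{loc}$ to an entire solution with values in $(0,1)$. We call it a *limit* of $u$.

### 2.1 Gradient bound

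The first estimate is an analogue of Modica's [Mo].

**Lemma 2.1 (Gradient bound).** *Every entire solution $0<u<1$ of (1.1) satisfies $|D\psi|\le1$. All derivatives of $\psi$ of positive order are bounded.*

**Proof.** Let $S=-P$, and suppose that $\rho e^{-c_0\psi/2}S$ is positive somewhere. Lemma A.1, applied to $u$ and $1-u$, gives $|Du|\le C\rho^{3/4}$. Hence this function tends to $0$ uniformly as $|\psi|\to\infty$. After replacing $u$ by a limit, it attains a positive maximum.

Put $a=\beta+c_0/2$. At the maximum, $2D^2\psi\,D\psi=DS=aS\,D\psi$, so $|D^2\psi|^2\ge a^2S^2/4$. Using (2.2) and $4\rho=1-\beta^2$, we obtain
$$\begin{aligned}0\le\mathcal L\big(\ln S+\ln\rho-\tfrac{c_0}2\psi\big)&\le-\tfrac12a^2S+(a^2-2\rho)(1+S)-a(2a+\beta S)\\&=-a^2-2\rho-\tfrac12\big(1-\tfrac14c_0^2\big)S<0 .\end{aligned}$$
So $|D\psi|\le1$. Each $\partial_j\psi$ is then a bounded solution of $\mathcal L\partial_j\psi=2\rho P\partial_j\psi$, and interior estimates give the last claim. ∎

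We record two consequences. With $F=\rho P+|D^2\psi|^2$, the equation gives
$$\rho X^2\le CF. \tag{2.3}$$
Next, fix a smooth $\chi_0\ge0$ with $\chi_0(s)=|s|$ for $|s|\ge1$. By (2.2) and $0<c_0<1$, there are $L,c_1>0$ such that
$$|\mathcal L\chi_0(\psi)|\le C\ \text{ everywhere},\qquad\mathcal L\chi_0(\psi)\ge c_1\ \text{ where }|\psi|\ge L. \tag{2.4}$$

### 2.2 Lower bound on the speed

The next lemma is in the spirit of the Liouville theorem of [LWWW]. For (1.1) it has a short proof.

**Lemma 2.2 (Steady states are unstable).** *If $0<u<1$ is a steady solution in $\mathbb R^N$, then $\Delta+f'(u)$ has a positive principal Dirichlet eigenvalue in some ball.*

**Proof.** Otherwise $\int|D\varphi|^2\ge\int f'(u)\varphi^2$ for all $\varphi\in H^1(\mathbb R^N)$. Take $\varphi=\rho\zeta$ with $\zeta=e^{-\sigma|x|}$. Since $\Delta\rho+f'(u)\rho=2\rho^2P$, we get
$$2\int\rho^3P\zeta^2\le\sigma^2\int\rho^2\zeta^2.$$
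Here $Z=-c_0$. By (2.2)–(2.4), for small $\varepsilon>0$ the function $\Gamma=P/2+\varepsilon\chi_0(\psi)$ satisfies
$$\mathcal L\Gamma+3\rho P\ge F+\varepsilon\mathcal L\chi_0(\psi)\ge\lambda$$
for some constant $\lambda>0$. Moreover $\mathcal L\Gamma=-\rho^{-2}\operatorname{div}(\rho^2D\Gamma)$, and $D\Gamma$ is bounded. Integrating against $\rho^2\zeta^2$ gives $\lambda\le C\sigma+\frac32\sigma^2$, which is false for small $\sigma$. ∎

**Proposition 2.3 (Sharp monotonicity).** *Every front satisfies $\psi_t\ge c_0$. If equality holds at one point, the front is planar.*

**Proof.** Let $\ell=\inf\psi_t\ge0$.

**Step 1: The infimum is attained by a limit.** For $\varepsilon>0$, a minimising sequence of $\psi_t+\varepsilon\chi_0(\psi)$ produces a limit of $u$ for which this function has a minimum. Since $\mathcal L\psi_t\ge0$, (2.4) forces $|\psi|<L$ there. Letting $\varepsilon\to0$, we find points $z_n$ with $|\psi(z_n)|\le L$ and $\psi_t(z_n)\to\ell$.

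Let $u_n=u(z_n+\cdot)\to w$. By the strong maximum principle, the limit has $\psi_t\equiv\ell$ for $t\le0$.

**Step 2: $\ell>0$.** If $\ell=0$, then $w$ is steady. Lemma 2.2 gives a ball $\mathcal B$ and a Dirichlet eigenfunction $\varphi>0$ with $\Delta\varphi+f'(w)\varphi=2\lambda\varphi$, $\lambda>0$. Fix $0<\varepsilon<\min_{\overline{\mathcal B}}w$ with $\varepsilon\|f''\|_\infty\le\lambda$.

Since $u_n\to0$ as $t\to-\infty$, for large $n$ there is a largest $t_n<0$ with $\max_{\overline{\mathcal B}}|u_n(\cdot,t_n)-w|=\varepsilon$. As $\partial_tu_n\ge0$, Green's formula shows that $I_n=\int_{\mathcal B}\varphi\,\partial_tu_n$ satisfies $I_n'\ge\lambda I_n$ on $[t_n,0]$. Therefore
$$\int_{\mathcal B}\varphi\,|u_n(\cdot,0)-u_n(\cdot,t_n)|=\int_{t_n}^0I_n\le I_n(0)/\lambda\to0 .$$
By equicontinuity, $u_n(\cdot,t_n)\to w$ uniformly in $\overline{\mathcal B}$. This contradicts the choice of $t_n$.

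**Step 3: Conclusion.** For the limit $w$ and $t\le0$, (2.2) now gives $P\equiv0$ and then $D^2\psi\equiv0$. So $\ell=c_0$. If $Z$ vanishes at a point for $u$ itself, the same argument shows that $u$ is planar at earlier times, hence at all times. ∎

In particular, limits of fronts are fronts. The constants below depend on $u$ only through bounds that pass to limits, so they are the same for all limits of $u$.

### 2.3 Concavity at large scale

Define $T$ by $\psi(x,T(x))=0$. The previous estimates give $|DT|\le1/c_0$. The next lemma is a uniform version of the concavity of blow-downs [MRR, W].

**Lemma 2.4 (Sublinear defect).** *For every $\eta>0$ there is $C_\eta$ such that*
$$\tfrac12\big(T(x+k)+T(x-k)\big)\le T(x)+\tfrac\eta2|k|+C_\eta,\qquad x,k\in\mathbb R^N.$$

**Proof.** Let $0<\varepsilon<1-c_0$, $c=c_0+2\varepsilon$ and $s_0=2/\varepsilon$. Take $\gamma\in C^2(\mathbb R)$ with
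$$\gamma=-M\ \text{ on }(-\infty,0],\qquad 0\le\gamma''\le\varepsilon,\qquad\gamma'=1\ \text{ on }[s_0,\infty).$$
Choose $M$ so large that $2U(\gamma(s_0))-1\le-c_0-\varepsilon$.

For $0\le ct\le R-N/\varepsilon$, the function $\bar\psi=\gamma(|x|+ct-R)$ is constant where $|x|\le N/\varepsilon$. Hence
$$\bar Z-\Delta\bar\psi-\bar\beta\bar P\ge(1-\gamma')\big(-\bar\beta(1+\gamma')-c_0-\varepsilon\big)\ge0,$$
and $U(\bar\psi)$ is a super-solution.

Shift time so that $\min_{|x|\le R}T=(M+s_0)/c_0$. Then $\psi(x,0)\le-M-s_0+(|x|-R)_+\le\bar\psi(x,0)$. Comparison gives $T(0)\ge(R-N/\varepsilon)/c$.

Thus, for all $x$ and $R>0$, there is $\bar x$ with $|\bar x-x|\le R$ and $T(\bar x)\le T(x)-R/c+C_\varepsilon$. The Lipschitz bound yields
$$\tfrac12\big(T(x+k)+T(x-k)\big)\le T(\bar x)+\frac{\sqrt{R^2+|k|^2}}{c_0}\le T(x)+\frac{2\varepsilon R}{c_0^2}+\frac{|k|^2}{2c_0R}+C_\varepsilon .$$
Take $R=|k|/\sqrt\varepsilon$ with $\varepsilon$ small. ∎

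### 2.4 Upper bound on the Laplacian

**Lemma 2.5 (Li–Yau type estimate).** *Under either assumption of Theorem 1.1,*
$$\sup\frac{\Delta v}v<4\kappa. \tag{H}$$

**Proof.** We have $\Delta v/v=u(\Delta\psi+|D\psi|^2)=u(Z+1-2uP)\le Z+1$. In case ii, $\psi_t=c\,\partial_N\psi\le c$, and (H) follows.

In case i, let $y=\ln v$. Its derivatives are bounded, $|Dy|\le u$, and
$$y_t=\Delta y-|Dy|^2+R(y),\qquad R=2u(u-\theta).$$
With $d=u-(2+\theta)/4$, we have $R'=\frac14(2-\theta)^2-4d^2$ and $R''=-8(1-u)d$. In particular $R''|Dy|^2\le\frac{32}{27}|d|$. Moreover
$$(\partial_t-\Delta+2Dy\cdot D)\Delta y=-2|D^2y|^2+R'\Delta y+R''|Dy|^2 .$$

Suppose that $M=\sup\Delta y\ge7-8\theta$, so that $M\ge3$. There is a maximising sequence along which the left side has non-negative lower limit. Therefore
$$\frac2NM^2\le\frac{(2-\theta)^2}4M+\max_{d}\Big(\frac{32}{27}|d|-4Md^2\Big)\le\frac{(2-\theta)^2}4M+\frac1{11M}.$$
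For $N\le10$ this gives $M\le\frac54(2-\theta)^2+\frac5{99}$. That is impossible, since
$$7-8\theta-\tfrac54(2-\theta)^2=2-3\theta-\tfrac54\theta^2\ge\tfrac3{16}.$$
Hence $\Delta v/v=\Delta y+|Dy|^2\le M+1<8-8\theta=4\kappa$. ∎

## 3. A three-point inequality

**Lemma 3.1 (Harmonic concavity).** *Let $\kappa>0$, $a_0,a_1\in\mathbb R$ and $B(w)=a_0-\kappa w+a_1/w$. Let $w_\pm>0$ satisfy $B_\pm:=B(w_\pm)\le4\kappa w_\pm$. Then there is $s\in[-1,1]$ such that*
$$\frac12\sum_\pm(1\pm s)^2B_\pm\le B\Big(\frac{w_++w_-}2\Big).$$
*If both $B_\pm$ are positive, one can take $|s|\le|B_+-B_-|/(B_++B_-)$.*

**Proof.** If $a_1\le0$, then $B$ is concave and $s=0$ works. Let $a_1>0$, so that $B$ decreases, and assume $w_-\le w_+$. If $B_+\le0$, take $s=1$.

Otherwise $0<B(w)\le4\kappa w$ on $[w_-,w_+]$. On this interval
$$2B'^2-BB''\ge2\Big(\kappa+\frac{a_1}{w^2}\Big)^2-\frac{8\kappa a_1}{w^2}\ge0,$$
so $1/B$ is convex. For $s=(B_--B_+)/(B_++B_-)$, the left side of the claimed inequality is the harmonic mean of $B_\pm$, and the claim follows. ∎

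Let $\omega$ be a smooth function on $\mathbb R^N$ with $|D\omega|\le1$ and $D^2\omega$ bounded. For $m\in\mathbb R$, $\eta>0$ and $h=(k,l)\in\mathbb R^N\times\mathbb R$, set
$$z_\pm=z\pm h+\big(m+\eta\,\omega(k)\big)e_t. \tag{3.1}$$

**Proposition 3.2 (Inequality at a contact point).** *Let $u$ be a front satisfying (H), and let $0<b<1$. There are $C,\eta_0>0$ with the following property. Let $\eta\le\eta_0$, and let $\underline u$ be smooth near $z_0$ with values in $(0,1)$. Assume that*
$$(z,h)\mapsto\tfrac12\big(v(z_+)+v(z_-)\big)-\underline v(z)$$
*has a local minimum equal to $0$ at $(z_0,h_0)$. Put $\delta=\eta D\omega(k_0)$. Then, at this point,*
$$0\le\underline Z\le C,\qquad0\le\underline P\le1,\qquad|\psi(z_\pm)-\underline\psi|\le C\underline X, \tag{3.2}$$
$$\mathcal N[\underline u]\ge-\underline\rho\,\big(c_0^2|\delta|^2\underline\beta+C\eta\,\underline X^{\,b}\big). \tag{3.3}$$
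*The constants do not depend on $m$ or $\underline u$. Those in (3.2) do not depend on $\omega$.*

**Proof.** A subscript $\pm$ denotes evaluation at $z_\pm$. Put $\tau=\underline v_t(z_0)$ and $p=D\underline v(z_0)$.

**Step 1: First order conditions.** They read
$$\underline E=\tfrac12(E_++E_-),\qquad(v_t)_\pm=\tau,\qquad Dv_\pm=p\mp\tau\delta .$$
Thus $\tau=E_\pm(c_0+Z_\pm)=\underline E(c_0+\underline Z)$, and $c_0+\underline Z$ is the harmonic mean of $c_0+Z_\pm$. Since $0\le Z\le C$, we get $0\le\underline Z\le C$ and $Z_\pm\le C\underline Z$. The ratios $E_\pm/\underline E$ lie in $[1/C,C]$ and equal $1+O(\underline X)$.

Next, $D\underline\psi$ is the mean of $D\psi_\pm$ with weights $E_\pm/(2\underline E)$. Jensen's inequality gives $0\le P_\pm\le C\underline P$. This proves (3.2). By Lemma A.1 applied to $Z$,
$$|DZ|_\pm+|Z_t|_\pm\le C\underline X^{\,b}. \tag{3.4}$$

**Step 2: Choice of $s$.** Let $B(w)=\tau+\kappa+2-\kappa w+2(|p|^2-1)/w$. By (2.1),
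$$\Delta v_\pm-B(v_\pm)=\frac2{v_\pm}\big(|Dv_\pm|^2-|p|^2\big)=\frac2{v_\pm}\big(\mp2\tau\,p\cdot\delta+\tau^2|\delta|^2\big). \tag{3.5}$$
This quantity is $O(\eta\underline E)$. So (H) gives $B(v_\pm)\le4\kappa v_\pm$ for small $\eta$. Let $s$ be given by Lemma 3.1. We claim that
$$|s|\le C\underline X. \tag{3.6}$$

Indeed, $|Dv_\pm|^2$ and $|p|^2$ all equal $\underline E^2(1+O(\underline X))$, so (3.5) is also $O(\underline E\,\underline X)$. Since $\Delta v=E(1+Z-2uP)$, we get $B(v_\pm)=\underline E(1+O(\underline X))$. When $\underline X$ is small, (3.6) follows from the last part of Lemma 3.1. Otherwise it follows from $|s|\le1$.

**Step 3: Second order condition.** For a unit vector $\xi$, move $z$ with velocity $(\xi,0)$ and $h$ with velocity $(s\xi,\delta\cdot\xi)$. Then $z_\pm$ has initial velocity $(1\pm s)(\xi,\pm\delta\cdot\xi)$ and acceleration $\eta s^2D^2\omega(\xi,\xi)\,e_t$. Summing over an orthonormal basis gives
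$$\Delta\underline v\le\frac12\sum_\pm(1\pm s)^2A_\pm+\eta\tau s^2\Delta\omega,\qquad A_\pm=\big(\Delta v\pm2\delta\cdot Dv_t+|\delta|^2v_{tt}\big)_\pm . \tag{3.7}$$

We have $Dv_t=\psi_tDv+E\,DZ$ and $v_{tt}=\psi_tv_t+EZ_t$, with $(\psi_t)_\pm=\tau/E_\pm$. We also have $2/v-1/E=\beta/E$. Using (3.4), (3.5) and then Step 1,
$$\begin{aligned}A_\pm&=B(v_\pm)+\frac{\beta_\pm}{E_\pm}\big(\mp2\tau\,p\cdot\delta+\tau^2|\delta|^2\big)+O(\eta\underline E\,\underline X^{\,b})\\&=B(v_\pm)\mp2c_0\underline\beta\,p\cdot\delta+c_0^2|\delta|^2\underline\beta\,\underline E+O(\eta\underline E\,\underline X^{\,b}).\end{aligned}$$
In (3.7), the terms in $p\cdot\delta$ add up to $-4sc_0\underline\beta\,p\cdot\delta$. By (3.6), this and the terms in $s^2|\delta|^2$ and $\eta s^2$ are $O(\eta\underline E\,\underline X)$. Lemma 3.1 now gives
$$\Delta\underline v\le B(\underline v)+\underline E\big(c_0^2|\delta|^2\underline\beta+C\eta\underline X^{\,b}\big).$$
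By (2.1) and $\underline\rho=\underline E/\underline v^2$, this is (3.3). ∎

## 4. Sub-solution

We lower a front slightly, so that it becomes a strict sub-solution wherever it is not planar. Set
$$Y=Z+\frac{c_0}4P,\qquad W=\frac{|DY|^2}{\sqrt Y},\qquad\Lambda=Y^{1-\nu}-aW,\qquad\tilde u=U(\psi-\varepsilon\Lambda). \tag{4.1}$$
By Proposition 2.3, $Y>0$ unless $u$ is planar. In the planar case we put $W=\Lambda=0$.

**Proposition 4.1 (A strict sub-solution).** *Let $u$ be a front. There are $\nu\in(0,\frac16]$ and $a,\varepsilon_0,C>0$ such that $\Lambda\ge0$, the function $\Lambda$ and its first derivatives are bounded, and for $0<\varepsilon\le\varepsilon_0$,*
$$\tilde\psi_t\ge c_0/2,\qquad\mathcal N[\tilde u]\le-C^{-1}\varepsilon\,\tilde\rho^{\,2}\tilde X^{2-\nu}. \tag{4.2}$$
*If translates of $u$ converge to a limit, the corresponding functions $\Lambda$ converge locally uniformly.*

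**Proof.** We may assume $Y>0$. Let $\mathcal L'=\mathcal L-2\rho P$.

**Step 1: The function $Y$.** By (2.2),
$$\mathcal LY=\rho P(2\psi_t-c_0|D\psi|^2)+\tfrac{c_0}2|D^2\psi|^2 .$$
Since $|DP|\le2|D^2\psi|$, it follows that
$$\tfrac{c_0}2F\le\mathcal L'Y\le\mathcal LY\le CF,\qquad|D\mathcal LY|\le C\sqrt F .$$
By Lemma A.1, the first and second derivatives of $Y$ in $(x,t)$ are $O(Y^{3/4})$. Hence
$$F\le CY^{3/4},\qquad W\le CY,\qquad|DW|+|W_t|\le C|DY|. \tag{4.3}$$
The bound on $W$ proves the last claim of the proposition.

We fix $\nu$ so small that
$$\begin{aligned}\mathcal L'Y^{1-\nu}&=(1-\nu)Y^{-\nu}\mathcal L'Y-2\nu\rho PY^{1-\nu}+\nu(1-\nu)Y^{-1-\nu}|DY|^2\\&\ge C^{-1}\big(Y^{-\nu}F+Y^{-1}|DY|^2\big).\end{aligned}$$

**Step 2: The function $W$.** Its role is to control $Y_t$. Differentiating the equation for $Y$ gives
$$\mathcal L|DY|^2\le-2|D^2Y|^2+C|DY|\big(|DY|+\sqrt F\big).$$
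Also $\mathcal LY^{-1/2}\le0$. The cross term in $\mathcal LW$ is
$$2Y^{-3/2}D^2Y(DY,DY)\le Y^{-1/2}|D^2Y|^2+Y^{-5/2}|DY|^4 .$$
Since $|DY|^2\le CY^{3/2}$, we obtain
$$\mathcal L'W\le\mathcal LW\le-Y^{-1/2}|D^2Y|^2+C\big(F+Y^{-1}|DY|^2\big).$$
For small $a$ we thus have $0\le\Lambda\le Y^{1-\nu}$ and
$$\mathcal L'\Lambda\ge C^{-1}G,\qquad G:=Y^{-\nu}F+Y^{-1}|DY|^2+Y^{-1/2}|D^2Y|^2. \tag{4.4}$$

**Step 3: Quantities controlled by $G$.** We have $|Y_t|\le C(F+|DY|+|D^2Y|)$. With (4.3), this gives $|DY|^2+Y_t^2\le CY^{1/2}G$. Next, $|D\Lambda|+|\Lambda_t|\le CY^{-\nu}(|DY|+|Y_t|)$, which is bounded. Using $\nu\le1/6$ and (2.3),
$$|D\Lambda|+|\Lambda_t|\le CY^{\nu/2}\sqrt G,\qquad\rho Y^{2-\nu}\le CG. \tag{4.5}$$
Therefore
$$\tilde X\le C\big(Y+|D\Lambda|+|\Lambda_t|\big)\le C(G/\rho)^{1/(2-\nu)}. \tag{4.6}$$

**Step 4: Conclusion.** We have $\beta-\tilde\beta=2\varepsilon\rho\Lambda+O(\varepsilon^2\rho\Lambda^2)$. By (2.1),
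$$\begin{aligned}\mathcal N[\tilde u]/\tilde\rho&=-\varepsilon\mathcal L\Lambda+(\beta-\tilde\beta)(P+2\varepsilon D\psi\cdot D\Lambda)+\varepsilon^2\tilde\beta|D\Lambda|^2\\&\le-\varepsilon\mathcal L'\Lambda+C\varepsilon^2\big(\rho P+\rho\Lambda|D\Lambda|+|D\Lambda|^2\big).\end{aligned}$$
By (4.5), the last bracket is at most $CG$. Since $\rho$ and $\tilde\rho$ are comparable, (4.4) and (4.6) give (4.2) for small $\varepsilon$. ∎

## 5. Convexity results for the Allen–Cahn–Nagumo equation

### 5.1 Proof of Theorem 1.1

By Lemma 2.5, (H) holds. Suppose that $E$ is not convex. Then there are $z^*$, $h^*$ and $m_0>0$ with
$$\tfrac12\sum_\pm E(z^*\pm h^*+m_0e_t)<E(z^*). \tag{5.1}$$

**Step 1: The comparison function.** Take $\nu$ and $\Lambda$ from Proposition 4.1, and set $b=1-\nu/4$. Fix $\varepsilon\le\varepsilon_0$ so small that (5.1) remains true with $\tilde E(z^*)$ on the right.

For a function $\chi(s)$, set $\mathcal M\chi=(c_0+2\beta)\chi'-\chi''$, where $\beta=2U(s)-1$. Fix $q\in(1,2-c_0)$. Then $\mathcal M\cosh(qs)\to+\infty$ as $|s|\to\infty$. For small $\sigma>0$, the function $\chi(s)=\frac12c_0^2s+\sigma\cosh(qs)$ therefore satisfies
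$$\mathcal M\chi\ge c_0^2\beta+\tfrac14c_0^3,\qquad U'(s)\chi(s)\to+\infty\ \text{ as }|s|\to\infty. \tag{5.2}$$
Define
$$\underline u=\tilde u-\eta^2\min\big(\tilde\rho\,\chi(\tilde\psi),\,K\big). \tag{5.3}$$
The first entry of the minimum is a corrector, as in [BSS]. The second exploits the stability of $0$ and $1$, as in [FM].

We take $\omega\ge|k|$ with $\omega(k)=|k|$ for $|k|\ge r$. The radius $r$ is chosen in Step 3 and depends only on $u$ and $m_0$. The large constant $K$ is chosen in Step 4. The number $\eta$ is chosen last, as small as needed.

For small $\eta$ we have $\sup\underline u<1$, and $\underline u<0$ where $\psi$ is very negative. Since $\chi$ is positive outside a bounded set,
$$\underline\psi\le\psi+C\eta^2\quad\text{where }\underline u>0. \tag{5.4}$$

**Step 2: A contact point.** With the notation (3.1), call $m\ge0$ admissible if
$$\tfrac12\big(E(z_+)+E(z_-)\big)\ge\underline E(z)\quad\text{for all }h\text{ and all }z\text{ with }\underline u(z)>0. \tag{5.5}$$
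The left side increases with $m$. For small $\eta$, $m_0$ is not admissible.

Let $d(z)=t-T(x)$, and suppose that $(m,z,h)$ violates (5.5). By Proposition 2.3, $\underline u(z)>0$ bounds $d(z)$ from below, and $\sup\underline u<1$ bounds $d(z_\pm)$ from above. By Lemma 2.4,
$$\tfrac12\big(d(z_+)+d(z_-)\big)\ge d(z)+m+\tfrac\eta2|k|-C_\eta .$$
So $m$, $d(z)$ and $k$, and then $l$, are bounded independently of the violating triple.

There is thus a least admissible $m>m_0$. Take violating triples $(m_n,z_n,h_n)$ with $m_n\uparrow m$, translate $z_n$ to the origin and pass to a limit. Replacing $u$ by this limit, we may assume that (5.5) holds with equality at some $(z_0,h_0)$.

The new front is not planar. Otherwise $E$ would be convex, and the left side of (5.5) would be at least $e^{c_0m_0}E(z_0)$, against (5.4). So $\Lambda$ is smooth.

Now $\underline u$ is the maximum of two smooth functions. We replace it near $z_0$ by one that attains the maximum at $z_0$. Then Proposition 3.2 applies.

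**Step 3: We may replace $|\delta|$ by $\eta$.** If $|k_0|\ge r$, then $|\delta|=\eta$. Assume $|k_0|<r$. From (3.2), $\psi_t\ge c_0$ and $|D\psi|\le1$, we get $|l_0|\le C(r+\underline X)$. With (5.4),
$$\psi(z_0)+c_0m_0-C(r+|l_0|)\le\psi(z_+)\le\psi(z_0)+C(\underline X+\eta^2).$$
Hence $m_0\le C_1(r+\underline X+\eta^2)$, where $C_1$ does not depend on $\omega$. We choose $r=m_0/(3C_1)$. Then $\underline X\ge r$ for small $\eta$, so that $\eta^2\le C\eta\underline X^{\,b}$.

In both cases, (3.3) gives at $z_0$
$$\mathcal N[\underline u]\ge-\underline\rho\,\big(c_0^2\eta^2\underline\beta+C\eta\,\underline X^{\,b}\big), \tag{5.6}$$
with $C$ independent of $K$ and $\eta$.

**Step 4: No contact near $0$ or $1$.** Suppose that $\underline u=\tilde u-K\eta^2$, so that $\tilde\rho\chi(\tilde\psi)\ge K$ at $z_0$. For large $K$, $\tilde u(z_0)$ is then close to $0$ or $1$. So $f'\le-c_2<0$ between $\underline u$ and $\tilde u$, with $c_2$ depending only on $\theta$. By (4.2),
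$$\mathcal N[\underline u]\le-C^{-1}\varepsilon\tilde\rho^{\,2}\tilde X^{2-\nu}-c_2K\eta^2 .$$

The functions $\underline u$ and $\tilde u$ have the same derivatives. Hence $\tilde\rho/\underline\rho=\underline\psi_t/\tilde\psi_t$, which lies in $[1/C,C]$ by (3.2) and (4.2). Since $|\tilde\rho-\underline\rho|\le K\eta^2$, we get $\underline X\le C(\tilde X+K\eta^2/\tilde\rho)$. Then (5.6) yields
$$C^{-1}\varepsilon\tilde\rho^{\,2}\tilde X^{2-\nu}+c_2K\eta^2\le C\eta^2+C\eta\tilde\rho\tilde X^b+C\eta(K\eta^2)^b .$$

As $\tilde X$ is bounded and $2b>2-\nu$, Young's inequality gives
$$c_2K\le C/\varepsilon+CK^b\eta^{2b-1}.$$
We fix $K$ with $c_2K>C/\varepsilon$. This case is then impossible for small $\eta$.

**Step 5: No contact in between.** We are left with $\underline u=\tilde u-\eta^2\tilde\rho\chi(\tilde\psi)$. By (5.2), $\tilde\psi(z_0)$ lies in a compact interval determined by $K$. Constants may now depend on $K$ and $\varepsilon$.

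We have $\underline\psi=\Theta(\tilde\psi)$, where $\Theta(s)=s-\eta^2\chi(s)+O(\eta^4)$ in $C^2_{loc}$. In particular $\underline X\le C(\tilde X+\eta^2)$. By (2.1),
$$\begin{aligned}\frac{\mathcal N[\underline u]}{\underline\rho}&=\Theta'\frac{\mathcal N[\tilde u]}{\tilde\rho}+\Theta'(c_0+\tilde\beta\tilde P)-c_0-\Theta''(1-\tilde P)-\underline\beta\big(1-\Theta'^2(1-\tilde P)\big)\\&=\Theta'\frac{\mathcal N[\tilde u]}{\tilde\rho}-\eta^2\mathcal M\chi(\tilde\psi)+O(\eta^2\tilde X+\eta^4).\end{aligned}$$
We combine this with (4.2), (5.2) and (5.6). The terms $c_0^2\eta^2\tilde\beta$ cancel, and
$$C^{-1}\tilde X^{2-\nu}+\tfrac14c_0^3\eta^2\le C\eta\tilde X^b+C\eta^{1+2b}.$$
Young's inequality gives
$$\tfrac14c_0^3\eta^2\le C\eta^{(2-\nu)/(2-\nu-b)}+C\eta^{1+2b}.$$
Both exponents on the right exceed $2$. This is a contradiction for small $\eta$, so $E$ is convex. ∎

**Proof of Corollary 1.2.** The sublevel sets of $u$ are those of $E$, and $u_t>0$. This gives smoothness and concavity. For a travelling front, $\partial_N\psi\ge c_0/c=\sin\alpha$ and $|D\psi|\le1$, which gives the slope bound. ∎

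### 5.2 Proof of Theorem 1.3

Let $\theta_n\uparrow1/2$. For large $n$, [HMR] provides a travelling front $\Phi_n$ of speed $c$ for the parameter $\theta_n$, radial in $x'$. Normalise it by $\Phi_n(0)=1/4$. Theorem 1.1 applies to $\Phi_n$. A subsequence converges to a profile $0<\Phi<1$ of speed $c$ for $\theta=1/2$. It is radial in $x'$ and non-decreasing in $x_N$, and $\Phi/(1-\Phi)$ is convex.

The limit $w(|x'|)=\Phi(x',-\infty)$ is a radial steady state with $w(0)\le1/4$ and $w/(1-w)$ convex. Suppose that $w$ is not constant. Then $w(0)>0$, and $w\to1$ at infinity by convexity. The quantity $w'^2-w^2(1-w)^2$ is non-increasing in the radius, negative at $0$, and tends to $0$ at infinity. This is impossible, so $w\equiv0$.

By convexity, $\Phi(x',+\infty)=1$. Thus $\Phi$ is a travelling front.

Chen and Gui [CG, Theorem 1.2 and Corollary 1.3] proved that, for the balanced equation and a given speed, monotone travelling fronts that are radial in $x'$ are unique up to translation. They also proved that the symmetry assumption is unnecessary if $N=2$. So every front in the statement is a translate of $\Phi$. ∎

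## 6. The Fisher–KPP equation

In this section $f(u)=u(1-u)$. The equations for $\psi$ and $v$ become
$$\psi_t=\Delta\psi+1-\beta|D\psi|^2,\qquad\Delta v=v_t+1-v+2|Dv|^2/v. \tag{6.1}$$
We use the following results of Guo, Wang and Zhou [GWZ, Section 1 and Theorem 2.1], who proved a conjecture of Hamel and Nadirashvili [HN].

* Every entire solution $0<u<1$ satisfies $0<u_t\le2f(u)$.
* Let $u_1,\dots,u_n$ be planar fronts of speeds at least $2$ with distinct velocities, one of which may be replaced by a translate of $U(t)$. Exactly one entire solution lies between $\max u_i$ and $\min(1,\sum u_i)$.
* Every entire solution $0<u<1$ is a locally uniform limit of solutions of this type.

**Proof of Theorem 1.4.** It suffices to treat a solution $u$ of this type. By uniqueness, $u$ is the increasing limit of the solutions equal to $\max u_i$ at time $-j$, as $j\to\infty$. Hence $u$ lies below every continuous viscosity super-solution that lies between $\max u_i$ and $1$.

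**Step 1: Planar fronts.** Let $U(\Psi(s))$ be a profile of speed $c\ge2$, and let $p=\Psi'>0$. Then
$$p'=cp-1+\beta p^2,\qquad p(-\infty)\le1,\qquad p(+\infty)=\mu>0,\quad\text{where }\mu^2+c\mu=1 .$$
At a zero of $p'$ we have $p''=2\rho p^3>0$. So if $p'\ge0$ at some point, then $p'>0$ and $p<\mu$ to its right. The equation then gives $p'<0$, a contradiction. Hence $p$ decreases and $p\le1$.

Let $Q=p'+p^2=cp-1+2up^2$. Where $Q\le0$,
$$Q'=(c+4up)p'+2\rho p^3\le-cp^2+2\rho p^3<0 .$$
Since $Q(+\infty)=\mu^2>0$, we get $Q>0$ everywhere.

Thus each $v_i=1/(1-u_i)$ is convex and $|D\psi_i|\le1$. Both facts are obvious for $U(t)$.

**Step 2: Bound on the Laplacian.** By (6.1), $U(\psi(x+k,t)+|k|)$ is a super-solution. By Step 1 it lies above each $u_i$, hence above $u$. So $|D\psi|\le1$. With $\psi_t\le2$,
$$\Delta v/v=u\psi_t-u+2u^2|D\psi|^2\le3 .$$

**Step 3: The envelope.** Let $w(z)=\inf_h\frac12\big(v(z+h)+v(z-h)\big)$. Then $\ln w$ is Lipschitz, and $\max v_i\le w\le v$ by Step 1.

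Let a smooth $\varphi$ touch $w$ from below at $z_0$, and let $h_j$ be a minimising sequence at $z_0$. The values $v(z_0\pm h_j)$ are bounded. A subsequence of $v(z_0\pm h_j+\cdot)$ therefore converges to solutions $v_\pm\ge1$ of (6.1), with $\Delta v_\pm\le3v_\pm$. Near $z=h=0$,
$$\varphi(z_0+z)\le\tfrac12\big(v_+(z+h)+v_-(z-h)\big),$$
with equality at $z=h=0$.

The three functions thus have the same first derivatives there. Taking $h=sz$ gives $\Delta\varphi\le\frac12\sum(1\pm s)^2\Delta v_\pm$ for every $s$. By Lemma 3.1 with $\kappa=1$,
$$\Delta\varphi\le\varphi_t+1-\varphi+2|D\varphi|^2/\varphi\quad\text{at }z_0 .$$
So $1-1/w$ is a viscosity super-solution above $\max u_i$. Hence $w\ge v$, and $v$ is convex. ∎

## 7. A bistable front which is not convex

We prove Theorem 1.5. The idea is that, far from the tip of a thin convex V, the cross-sections are almost steady and must be ordered. We choose $f$ so that the steady states cross.

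**Step 1: The nonlinearity.** Let $f_0$ have the zeros and signs in the statement, with $\int_0^1f_0=0$ and $f_0(s)=-s$ on $[0,\frac14]$. Let $g$ be smooth, with
$$0<g(s)\le s\ \text{ for }s>0,\qquad g(s)=s\ \text{ outside }(2,4),\qquad g=\tfrac1{20}\ \text{ on }[3,\tfrac72].$$
For $\varepsilon<1/16$, set $f_\varepsilon(s)=-\varepsilon g(s/\varepsilon)$ on $[0,\frac14]$ and $f_\varepsilon=f_0$ elsewhere. Then $f_\varepsilon$ has the required zeros and signs, and $\int_0^1f_\varepsilon>0$.

Let $V_m$ solve $V''=g(V)$ with $V(0)=m$ and $V'(0)=0$. The convex function $V_1$ equals $\cosh x$ until it reaches $2$, so $V_1(4)>5$. On $[0,4]$ we have $V_3=3+x^2/40$. Thus
$$V_1(4)>V_3(4). \tag{7.1}$$

Fix $c$ larger than the planar speeds of all the $f_\varepsilon$, which are bounded. By [HMR, NT] there is a V-shaped front $\Phi_\varepsilon(x,y)$, solving
$$\Delta\Phi-c\Phi_y+f_\varepsilon(\Phi)=0\quad\text{in }\mathbb R^2 .$$
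It increases from $0$ to $1$ in $y$, is even in $x$, is non-decreasing in $|x|$, and tends to $1$ as $|x|\to\infty$.

Suppose that all its sublevel sets are convex, for a sequence $\varepsilon\to0$. Fix $m\in\{1,3\}$ and translate in $y$ so that $\Phi_\varepsilon(0,0)=m\varepsilon$. By Harnack's inequality, a subsequence of $\Phi_\varepsilon/\varepsilon$ converges locally to a solution $V>0$ of $\Delta V-cV_y=g(V)$. We will show that $V=V_m$. Since $\Phi_\varepsilon$ increases in $y$, this implies $V_1\le V_3$, against (7.1).

**Step 2: The two sides are almost vertical.** Let $I(y)=\int_0^\infty\Phi_x\Phi_y\,dx$, which is non-negative and bounded. Multiplying the equation by $\Phi_x$ gives
$$cI-I'=H,\qquad H(y)=\tfrac12\Phi_y(0,y)^2+\int_{\Phi(0,y)}^1f_\varepsilon .$$
Hence $I(y)=\int_0^\infty e^{-cs}H(y+s)\,ds$. The function $H$ is bounded independently of $\varepsilon$, and it tends to $0$ uniformly on each half-line $(-\infty,J]$ as $\varepsilon\to0$. The same is therefore true of $I$.

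We claim that for fixed $j,J>0$ and small $\varepsilon$,
$$y\le J\ \text{ and }\ \Phi_\varepsilon(x,y+j)=\tfrac14\quad\Longrightarrow\quad\Phi_\varepsilon(x,y)\ge\tfrac18. \tag{7.2}$$
Otherwise take points $(x_\varepsilon,y_\varepsilon)$ where this fails, with $x_\varepsilon\ge0$. By Harnack's inequality, $x_\varepsilon\to\infty$. A subsequence of the translates of $\Phi_\varepsilon$ converges to a solution $w$ for $f_0$, with $w_xw_y\equiv0$, $w_y\ge0$ and $w_y\not\equiv0$.

By the strong maximum principle $w_y>0$, so $w=w(y)$. It increases from $0$ to some $\ell\in\{\frac12,1\}$. Then $c\int w'^2=\int_0^\ell f_0\le0$, a contradiction.

**Step 3: $V$ is bounded on the axis.** Let $\Omega=\{y<J,\ \Phi_\varepsilon(x,y+j)<\frac14\}$. On $[0,\frac14]$ we have $0\le f_\varepsilon(s)+s\le4\varepsilon$. Therefore
$$\Phi_\varepsilon(x,y+j)-2\Phi_\varepsilon(x,y)-4\varepsilon-e^{c(y-J)}$$
is a bounded sub-solution of $-\Delta+c\partial_y+1$ in $\Omega$. Whenever (7.2) holds, it is non-positive on $\partial\Omega$, hence in $\Omega$.

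To remove the last term after dividing by $\varepsilon$, we need a larger $J$. The proof of (7.2) uses only that $\Phi_\varepsilon(0,J)\to0$, so it also applies to any $J=J_\varepsilon$ with this property. By Harnack's inequality, $\Phi_\varepsilon(0,y)\le C\varepsilon e^{C_0y}$ for $y\ge0$. We now show that $C_0$ may be taken less than $c$, provided $c$ was fixed large enough.

Let $M_0$ bound all the $|f_\varepsilon'|$. The function $\Phi_y/\Phi$ is bounded, by Harnack's inequality. Put $\lambda_\pm=\frac12\big(c\pm\sqrt{c^2-4M_0-4}\big)$, and let $\zeta(x)=1/\cosh x$, so that $|\zeta''|\le\zeta$. The bounded positive function $n(y)=\int_{\mathbb R}\zeta\,\Phi_\varepsilon\,dx$ satisfies
$$n''-cn'+(M_0+1)n\ge0 .$$
So $e^{-\lambda_+y}(n'-\lambda_-n)$ is non-decreasing. It tends to $0$ at $+\infty$, whence $n'\le\lambda_-n$.

The same argument works with $\zeta=1/\cosh(Ax)$ and $M_0+A^2$ in place of $M_0+1$. We need a value of $A$, independent of $c$, for which $n(0)\le C\varepsilon$. For this, note that $e^{-cy/2}\Phi_\varepsilon$ solves a Schrödinger equation with potential $c^2/4+O(M_0)$, and that $\Phi_\varepsilon$ has the representation
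$$\Phi_\varepsilon=\mathcal G*\big(f_\varepsilon(\Phi_\varepsilon)+(M_0+1)\Phi_\varepsilon\big),$$
with $\mathcal G$ the Green function of $-\Delta+c\partial_y+M_0+1$. Rather than estimate this kernel, we use a sharper and simpler fact: $\Phi_\varepsilon$ is less steep than the planar front $U_\varepsilon$. Indeed, $\Phi_\varepsilon$ is the least solution above the maximum of its two asymptotic planar fronts [NT]. It is therefore the limit of the parabolic flow issued from that maximum, for which $U_\varepsilon^{-1}$ of the initial datum is $1$-Lipschitz.

This bound is preserved by the flow. To see it, write the solution as $U_\varepsilon(\psi)$. Then $\psi_t=\Delta\psi+c_\varepsilon+(U_\varepsilon''/U_\varepsilon')(\psi)\,(|D\psi|^2-1)$, where $c_\varepsilon$ is the planar speed. So $|D\psi|^2-1$ is a sub-solution of a linear equation, and remains non-positive.

Hence $|D\Phi_\varepsilon|\le U_\varepsilon'\circ U_\varepsilon^{-1}(\Phi_\varepsilon)\le A_0\Phi_\varepsilon$, where $A_0=\sup_\varepsilon\sup U_\varepsilon'/U_\varepsilon$ is finite and does not depend on $c$. This bound alone gives what we need:
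$$\Phi_\varepsilon(0,y)\le m\varepsilon\,e^{A_0y},\qquad y\ge0 .$$

We fix $c>2A_0$ from the start and take $J_\varepsilon=|\ln\varepsilon|/(2A_0)$. Then $\Phi_\varepsilon(0,J_\varepsilon)\to0$ and $e^{-cJ_\varepsilon}=o(\varepsilon)$. Dividing the comparison inequality by $\varepsilon$ and passing to the limit gives $V(0,j)\le2m+4$ for every $j>0$.

**Step 4: Conclusion.** Let $M=2m+4$. For $s\ge M$, the set $\{V\le s\}$ is closed, convex and contains the $y$-axis. It is therefore invariant under vertical translations. So $V_y=0$ on $\{V>M\}$.

This set is not empty, since a bounded $V$ would satisfy $g(\sup V)\le0$. As $V_y\ge0$, the strong maximum principle gives $V_y\equiv0$. Since $V$ is even and $V(0,0)=m$, we get $V=V_m$. ∎

## Appendix: an interpolation inequality

**Lemma A.1 (Derivatives of small super-solutions).** *Let $w\ge0$ be smooth on $\mathbb R^{N+1}$ and bounded together with each of its derivatives. Assume $w_t-\Delta w\ge-M(|Dw|+w)$. Then for every $b\in(0,1)$ and all $\alpha,i$,*
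$$|D^\alpha\partial_t^iw|\le Cw^b,$$
*where $C$ depends only on $N,M,b,\alpha,i$ and the bounds on $w$ and its derivatives.*

**Proof.** We work at the origin. For $r\le1$ let $Q_r=\{|x|<r,\ -2r^2<t<-r^2\}$. By the weak Harnack inequality [Tr], the mean of $w$ over $Q_r$ is at most $Cw(0)$.

Let $\Pi$ be the Taylor polynomial of $w$ of degree $n\ge j:=|\alpha|+2i$. The mean of $|\Pi|$ over $Q_r$ is at most $C(w(0)+r^{n+1})$. Equivalence of norms, applied to $\Pi(rx,r^2t)$, gives
$$r^j|D^\alpha\partial_t^iw(0)|\le C\big(w(0)+r^{n+1}\big).$$
Take $r=\min(1,w(0)^{1/(n+1)})$, or let $r\to0$ if $w(0)=0$. Then choose $n$ with $j/(n+1)\le1-b$. ∎
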